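# Commensurable CoHopficity of Hyperbolic Groups without Hanging Fuchsian Subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Stark and Woodhouse that a one-ended hyperbolic group with no hanging Fuchsian vertex in its JSJ decomposition is commensurably coHopfian.

## 1. Introduction

Let $G$ be a one-ended hyperbolic group. Sela [Sel] proved, for torsion-free $G$, that every injective endomorphism of $G$ is onto. This paper concerns injective homomorphisms $\phi:H\to G$ that are defined only on a finite index subgroup $H\le G$. If $\phi(H)$ has finite index, then $[G:\phi(H)]=[G:H]$ by Lazarovich's finite index rigidity theorem [Laz]. The group $G$ is *commensurably coHopfian* if $\phi(H)$ always has finite index.

Whyte asked whether all one-ended hyperbolic groups have this property [Bes]. Poincaré duality groups have it, by Strebel [Str]. Stark and Woodhouse [SW] answered the question negatively, using amalgams of surface groups. Their embeddings exploit the flexibility of the surfaces, and they conjectured that such surfaces must be present in Bowditch's JSJ decomposition [Bow].

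**Conjecture 1.1** (Stark–Woodhouse). *If a one-ended hyperbolic group is not commensurably coHopfian, then its JSJ decomposition has a maximal hanging Fuchsian vertex group.*

As far as we know, this was open even for groups with trivial JSJ decomposition and embeddings with quasiconvex image.

**Theorem A.** *Let $G$ be a one-ended hyperbolic group whose JSJ decomposition has no maximal hanging Fuchsian vertex group. For every finite index subgroup $H\le G$ and every injective homomorphism $\phi:H\to G$,*
$$[G:\phi(H)]=[G:H].$$

The group may have torsion, and $\phi(H)$ is not assumed to be quasiconvex. We do not address which groups with hanging Fuchsian vertices are commensurably coHopfian.

*Examples.* The hypothesis holds in several familiar classes.

**Corollary 1.2.** *The following are commensurably coHopfian: infinite hyperbolic groups with property (T), hyperbolic groups whose boundary is a Menger curve or a Sierpiński carpet, hyperbolic groups $F_n\rtimes\mathbb Z$ with $n\ge2$, and, with overwhelming probability, random groups at density less than $1/2$.*

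*Mutual embeddings.* Theorem A also gives a statement of Cantor–Bernstein type.

**Corollary 1.3.** *Let $G$ be as in Theorem A and let $G'$ be any group. If each of $G,G'$ has a finite index subgroup that embeds in the other, then they are abstractly commensurable.*

*Average distortion.* Sela's proof iterates $\phi$ and applies a finiteness theorem for embeddings. When $H\neq G$, the domains of the iterates shrink and that theorem no longer applies.

Our substitute comes from the work of Lazarovich, Krishna M S and Mj [LKM]. They bound the average distortion of $\phi$ by observing that Delzant's tracks [Del] have few dead-ends, and that without cut pairs the dead-ends control the size of a minimal track. We extend their bound as follows.

**Theorem B.** *Let $G$ be as in Theorem A and not virtually a surface group. Let $V$ be a rigid vertex group of its JSJ decomposition, with finite generating set $S$. There is $C$ such that every injective $\phi:H\to G$ with $[G:H]<\infty$ admits a $\phi$-equivariant map $\Phi:G\to G$ with*
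$$\frac1{[G:H]}\sum_{g\in H\backslash G}\ \sum_{s\in S}d_G(\Phi(g),\Phi(gs))\le C.$$

For residually finite $G=V$ and sufficiently deep $H$, this is the upper bound in [LKM, Theorem A]. Residual finiteness appears to be a real restriction, in view of the preprint [OAI].

*Outline of the paper and of the proof of Theorem A.* In Section 2 we construct random cylinders in any non-elementary hyperbolic group. They replace the globally stable cylinders of [PSZ] used in [LKM].

In Section 3 we prove a version of the codimension-one Cheeger inequality of [LKM] along rigid vertex groups. In Section 4 we deduce Theorem B.

In Section 5 we show that maps of bounded average distortion have small fibres at most points.

Section 6 contains the main new step. We iterate $\phi$ with random conjugations and represent the iterates by maps of bounded average distortion. Points present at one stage remain present at later stages. Hilbert's inequality lets us reverse time in this statement, so that they were already present at an earlier stage. Hence an iteration can neither keep creating new points nor shrink an axis.

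In Section 7 we use these two facts to show that $\phi$ induces a surjection of the JSJ tree. The corollaries are proved in Section 8.

### Setup and notation

*The tree $T$.* Infinite index subgroups of virtual surface groups are virtually free, so we exclude these groups from now on. Fix $G$ as in Theorem A, with word metric $d_G$. The boundary $\partial G$ is connected and locally connected [BM, Swa].

Let $T$ be the JSJ tree, which may be a point. We use the following description from [Bow]; see [PS] for the formulation by inseparable sets.

- **(J1)** $G$ acts cocompactly on $T$ with two-ended edge stabilizers. Every edge joins a *rigid* vertex to a *two-ended* vertex. Two-ended vertices have two-ended stabilizers and finite valence at least two. The stabilizers of distinct two-ended vertices have finite intersection.
- **(J2)** The stabilizer $G_v$ of a rigid vertex is non-elementary and quasiconvex. If $P\subset\partial G$ has at most two points, then $\Lambda G_v\setminus P$ lies in one component of $\partial G\setminus P$. Here $\Lambda G_v$ is the limit set.

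*The space $X$.* Let $V_1,\dots,V_k$ be the stabilizers of representatives of the orbits of rigid vertices. Fix finite symmetric generating sets $S_t\subset V_t\setminus\{1\}$.

Put $X=G\times\{1,\dots,k\}$, with $G$ acting on the left. The *type* of $x=(g,t)$ is $t$, and we write $xu=(gu,t)$ for $u\in V_t$. The *leaf* of $x$ is $L(x)=xV_t$. Leaves correspond to rigid vertices of $T$.

Each leaf carries the word metric $d$ of $V_t$. It is hyperbolic, non-amenable and bi-Lipschitz to $d_G$. Balls in leaves are denoted $\mathcal B_R(x)$, and $\beta(R)$ is their largest cardinality.

*Admissible maps.* A map $f:X\to X$ is *admissible* if it sends each leaf into a leaf and is equivariant for some injective $\phi:H\to G$ with $[G:H]<\infty$. Elements of $G$ are admissible, as are compositions of admissible maps.

We write $f\sim f'$ if the two maps are equivariant for a common $\phi$ and send each leaf into the same leaf.

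**Lemma 1.4.** *Every injective $\phi:H\to G$ with $[G:H]<\infty$ has a $\phi$-equivariant admissible map.*

*Proof.* Let $H$ act on $T$ through $\phi$. Edge stabilizers are finite or two-ended. If $h\in H$ is hyperbolic for this action, then its fixed points in $\partial H=\partial G$ are separated by the limit set of the stabilizer of an edge on its axis [Bow, §1].

For a rigid vertex $v$, (J2) therefore shows that $H_v=H\cap G_v$ contains no such element. Being finitely generated and non-elementary, $\phi(H_v)$ fixes a unique vertex, which is rigid. This gives an equivariant map on the set of leaves. Lift it on representatives of the $H$-orbits in $X$ and extend equivariantly. ∎

*Averages.* If a function $a$ on $X$ is invariant under a finite index subgroup $H$, then $\operatorname{Avg}a$ is its mean over $H\backslash X$. The *density* of an $H$-invariant set of points or tuples is its number of orbits divided by $|H\backslash X|$. Set
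$$|\nabla f|(x)=\max_{d(x,x')=1}d(fx,fx'),\qquad \operatorname{AD}(f)=\operatorname{Avg}|\nabla f|.$$
If $H$ acts freely on a set $Z$ and $a:Z\times G\to[0,\infty)$ satisfies $a(hz,\phi(h)p)=a(z,p)$, then
$$\sum_{z\in H\backslash Z}\ \sum_{p\in G}a(z,p)=\sum_{p\in\phi(H)\backslash G}\ \sum_{z\in Z}a(z,p).\tag{1.1}$$

*Delta notation.* Following [LKM], $\boldsymbol\delta$ stands for a positive constant that depends only on the fixed data and may change at each occurrence. Further dependence is written $\boldsymbol\delta(R)$.

## 2. Random cylinders

In this section $\Gamma$ is any non-elementary hyperbolic group with a word metric $d$. The constructions are in the spirit of the cylinders of Rips and Sela [RS] and the averaged bicombing of Mineyev [Min].

### 2.1. Cylinders

Let $\hat d$ be a suitably rescaled Green metric on $\Gamma$, with Gromov product $(x|y)_p$. It is left invariant, quasi-isometric to $d$, and additive up to $\boldsymbol\delta$ along $d$-geodesics [BHM]. So $(x|y)_p$ and $d(p,[x,y])$ are bounded by affine functions of each other. By Nica and Špakula [NS],
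$$e^{-(x|z)_p}\le e^{-(x|y)_p}+e^{-(y|z)_p}.\tag{2.1}$$

Choose $\theta_0$ with $(x|y)_p\le\theta_0$ whenever $p\in[x,y]$. Let $\theta$ be uniformly distributed in $[\theta_0,\theta_0+1]$, and put
$$C(x,y)=\{p:(x|y)_p\le\theta\},\qquad \Delta(x,y,z)=C(x,y)+C(y,z)+C(z,x),$$
where $+$ is symmetric difference. The cylinders are symmetric and equivariant. Each contains $[x,y]$ and lies within $\boldsymbol\delta$ of it.

**Lemma 2.1.** $\mathbb E|\Delta(x,y,z)|\le\boldsymbol\delta$ *for all $x,y,z\in\Gamma$.*

*Proof.* Let $c$ be a centre of the triangle $xyz$. The three cylinders lie within $\boldsymbol\delta$ of the legs $[c,x],[c,y],[c,z]$. So they contain at most $\boldsymbol\delta$ points at any given distance $s$ from $c$.

Let $p$ be within $\boldsymbol\delta$ of $[c,x]$, at distance $s$ from $c$. Then $(x|y)_p,(x|z)_p\le\boldsymbol\delta$ and $(y|z)_p\ge s/\boldsymbol\delta-\boldsymbol\delta$. By (2.1),
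$$|(x|y)_p-(x|z)_p|\le\boldsymbol\delta e^{-s/\boldsymbol\delta}.\tag{2.2}$$
For $s\ge\boldsymbol\delta$, the point $p$ lies in $\Delta(x,y,z)$ only if $\theta$ falls between these two numbers. The other legs are symmetric. Sum over $s$. ∎

### 2.2. Paths and fillings

Chains in this subsection are integral, and $|\cdot|$ is the $\ell^1$-norm.

**Lemma 2.2.** *In a sufficiently large Rips complex of $\Gamma$ there is a random family of edge paths $q(x,y)$ from $x$ to $y$, with $\Gamma$-invariant law, such that $q(y,x)=-q(x,y)$ and*
$$|q(x,y)|\le\boldsymbol\delta\, d(x,y),\qquad \mathbb E|q(x,y)+q(y,z)+q(z,x)|\le\boldsymbol\delta.$$

*Proof.* Put $b_{xy}(p)=\hat d(x,p)-\hat d(y,p)$. This is a uniform quasi-isometry from $C(x,y)$ to the interval $[b_{xy}(x),b_{xy}(y)]$. So there is $R_0$ such that, if $d(x,y)\ge R_0$, each $p\in C(x,y)$ is within $R_0$ of a point $u$ with $|b_{xy}(u)-b_{xy}(p)|\ge1$.

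Take variables $\epsilon_{p,u}$, uniform in $[0,1]$ and independent of each other and of $\theta$. Set
$$h_{xy}(p)=b_{xy}(p)+\sum_{d(u,p)\le R_0}\epsilon_{p,u}\big(b_{xy}(u)-b_{xy}(p)\big).$$
Then $h_{yx}=-h_{xy}$ and $|h_{xy}-b_{xy}|\le\boldsymbol\delta$. If $d(x,y)\ge R_0$, the values of $h_{xy}$ on $C(x,y)$ are independent and have probability densities at most $1$.

In this case let $q(x,y)$ start at $x$, visit the points of $C(x,y)$ in increasing order of $h_{xy}$, and end at $y$. Its steps have length at most $\boldsymbol\delta$. If $d(x,y)<R_0$, let $q(x,y)$ be the edge from $x$ to $y$, or zero if $x=y$.

The edges of $q(x,y)$ at a point $p$ are determined by the ordered set of points of $C(x,y)$ within $\boldsymbol\delta$ of $p$, together with any endpoint lying there. Let $p$ be near the leg $[c,x]$, at distance $s\ge\boldsymbol\delta$ from $c$. The function $b_{xy}-b_{xz}$ differs from $2(x|z)_\bullet-2(x|y)_\bullet$ by a constant. By (2.2), $h_{xy}-h_{xz}$ is within $\boldsymbol\delta e^{-s/\boldsymbol\delta}$ of a constant near $p$.

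So the two ordered sets near $p$ coincide, except with probability $\boldsymbol\delta e^{-s/\boldsymbol\delta}$. When they coincide, $q(x,y)$ and $q(z,x)$ cancel at $p$. Sum over $p$. ∎

Take the Rips complex large enough to be contractible. By Lang [Lan], for each $j\ge1$, every integral $j$-cycle $z$ in it bounds an integral chain of norm at most $\boldsymbol\delta(j)|z|$.

**Corollary 2.3.** *There is a random chain map $Q$ from the complex of ordered tuples of $\Gamma$ to the chains of the Rips complex, with $\Gamma$-invariant law and $Q(x)=x$, such that:*

1. *$Q(\sigma)$ is supported within $\boldsymbol\delta(j,\operatorname{diam}\sigma)$ of $\sigma=(x_0,\dots,x_j)$;*
2. *$\mathbb E|Q(\sigma)|\le\boldsymbol\delta(j)$ if $j\ge2$.*

*Proof.* Fix a filling $\operatorname{Fill}(z)$ of least norm for each cycle $z$. Put $Q(x,y)=q(x,y)$ and, inductively, $Q(\sigma)=x_0\operatorname{Fill}(x_0^{-1}Q(\partial\sigma))$. Item 2 follows from Lemma 2.2 and Lang's theorem. For item 1, note that $|Q(\sigma)|\le\boldsymbol\delta(j,\operatorname{diam}\sigma)$ and that each component of the support of a least filling meets its boundary. ∎

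## 3. A Cheeger inequality along the leaves

Let $Y$ be the 2-skeleton of a Rips complex of $G$ with parameter at least $\boldsymbol\delta$. Cochains in Sections 3 and 4 have coefficients in $\mathbb Z/2$, and we identify them with their supports.

The inequality of [LKM, Theorem B] fails when $G$ splits over a two-ended subgroup. We show that it survives on the edges $\{x,xs\}$ with $s\in S_t$.

### 3.1. Barycenters

For a finite set $A\subset G$, let $\operatorname{Bar}_R(A)$ be the set of points within $R$ of all three sides of some geodesic triangle with vertices in $A$. Degenerate triangles are allowed. The next lemma is a variant of the count for barycentrically thick sets in [LKM, §6].

**Lemma 3.1.** $|\operatorname{Bar}_R(A)|\le\boldsymbol\delta(R)|A|$.

*Proof.* Assume $|A|\ge2$ and fix $o\in A$. Choose geodesics $[o,a]$, $a\in A$, whose union is a tree, and call distance from $o$ *height*. Cutting at branch points and at points of $A$ divides the tree into at most $2|A|$ arcs.

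By tree approximation for four points, each point of $\operatorname{Bar}_R(A)$ is within $\boldsymbol\delta(R)$ of a centre of a triangle $oaa'$ with $a,a'\in A$. Ignoring centres near $o$, we may assume $a,a'\ne o$. Let $n$ be the Gromov product of $a,a'$ at $o$ for $d_G$. Choose arcs $I\subset[o,a]$ and $I'\subset[o,a']$ containing the points of height $n$.

The upper endpoints of $I$ and $I'$ have Gromov product within $\boldsymbol\delta$ of $n$. So the pair $(I,I')$ determines the centre up to distance $\boldsymbol\delta$.

The two geodesics fellow travel up to height $n$. Hence the higher of the two lower endpoints is within $\boldsymbol\delta$ of the other arc. There are therefore at most $\boldsymbol\delta|A|$ such pairs. ∎

**Lemma 3.2.** *For every finite $\Xi\subset\Lambda V_t$ there is $R$ with the following property. If $1\notin\operatorname{Bar}_R(A)$, then there is a connected $Z\subset\partial G$, containing all but at most two points of $\Xi$, such that every geodesic ray from $1$ to $Z$ avoids $A$.*

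*Proof.* Suppose $A_n$ is a counterexample for $R=n$. Pass to a Hausdorff limit $P$ in $G\cup\partial G$. Since $d_G(1,A_n)>n$, we have $P\subset\partial G$. Also $|P|\le2$, since three distinct limit points would give triangles with centres at bounded distance from $1$.

By (J2) and local connectivity, $\Xi\setminus P$ lies in a compact connected set $Z\subset\partial G\setminus P$. The union of the rays from $1$ to $Z$ accumulates only on $Z$. So it misses $A_n$ for large $n$, a contradiction. ∎

### 3.2. The inequality

**Proposition 3.3.** *Fix a type $t$. To each finitely supported $\lambda\in C^1(Y)$ one can assign, equivariantly, a set $B(\lambda)\subset G$ and a function $\nu:G\to\mathbb Z/2$ such that:*

1. *$|B(\lambda)|\le\boldsymbol\delta|\mathbf d\lambda|$;*
2. *$\lambda(x,xs)=\nu(x)+\nu(xs)$ whenever $x\notin B(\lambda)$ and $s\in S_t$;*
3. *$\nu$ is supported within $\boldsymbol\delta(\operatorname{diam}\lambda)$ of $\lambda$.*

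*Proof.* Fix distinct points $\xi_1,\dots,\xi_5\in\Lambda V_t$ and geodesic rays $r_i$ from $1$ to $\xi_i$. Let $\nu(x)$ be the majority value among $\lambda(xr_1),\dots,\lambda(xr_5)$. If $\nu(x)=1$, then three of these diverging rays meet $\lambda$. This gives item 3.

Take $R$ from Lemma 3.2 for $\Xi=\{s\xi_i:s\in S_t\cup\{1\},\ i\le5\}$. Let $A$ be the set of vertices of triangles in $\mathbf d\lambda$, and put $B(\lambda)=\operatorname{Bar}_R(A)$. Item 1 is Lemma 3.1.

For item 2 assume $x=1$, and let $Z$ be given by Lemma 3.2. Two rays from $1$ to equal or sufficiently close points of $Z$ fellow travel until they have left a ball containing $\lambda$. Join them by a ladder of triangles of $Y$. The rays avoid $A$, so no triangle of the ladder is in $\mathbf d\lambda$, and $\lambda$ has the same value on both rays.

As $Z$ is connected, $\lambda$ has one value on all rays from $1$ to $Z$. At least three of the $\xi_i$ lie in $Z$, so this value is $\nu(1)$.

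Also, at least three of the points $s\xi_i$ lie in $Z$. For each of them, a ladder between $sr_i$ and a ray from $1$ to $s\xi_i$ gives $\lambda(sr_i)=\nu(1)+\lambda(1,s)$. Hence $\nu(s)=\nu(1)+\lambda(1,s)$. ∎

## 4. Average distortion

### 4.1. Tightening

We apply $C$ and $\Delta$ to points of $X$ through the projection $X\to G$.

**Proposition 4.1.** *To each admissible $f$ one can assign an admissible $\bar f\sim f$, equivariant for every homomorphism for which $f$ is, such that*
$$\operatorname{AD}(\bar f)\le\boldsymbol\delta\qquad\text{and}\qquad\overline{gfg'}=g\bar fg'\quad(g,g'\in G).$$

*Proof.* Let $f$ be equivariant for $\phi:H\to G$. Work on one type $t$ at a time, identifying $G\times\{t\}$ with $G$.

**Tracks.** For $p\in G$ let $\lambda_p$ be the set of edges $\{x,x'\}$ of $Y$ with $p\in C(fx,fx')$. A triangle $\sigma$ lies in $\mathbf d\lambda_p$ exactly when $p\in\Delta(f\sigma)$.

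Since $\phi$ is injective, $f$ is Lipschitz and uniformly proper for $d_G$. So the diameter of $\lambda_p$ is bounded in terms of $f$. Let $B_p$ and $\nu_p$ be given by Proposition 3.3. By item 3, the number of $p$ with $\nu_p(x)=1$ is bounded in terms of $f$, uniformly in $x$ and $\theta$.

Put $w(x)=\mathbb E\,\#\{p:x\in B_p\}$. By (1.1) and Lemma 2.1,
$$\sum_{x\in H\backslash G}w(x)=\mathbb E\sum_{p\in\phi(H)\backslash G}|B_p|\le\boldsymbol\delta\,\mathbb E\sum_{p\in\phi(H)\backslash G}|\mathbf d\lambda_p|\le\boldsymbol\delta\sum_\sigma\mathbb E|\Delta(f\sigma)|\le\boldsymbol\delta[G:H],\tag{4.1}$$
where $\sigma$ runs over the $H$-orbits of ordered triangles.

**A large scale bound.** For an edge path $x_0,\dots,x_n$ in a leaf,
$$C(fx_0,fx_n)=\sum_{i=1}^nC(fx_{i-1},fx_i)+\sum_{i=2}^n\Delta(fx_0,fx_{i-1},fx_i).$$
A point $p$ belongs to the first sum when $\lambda_p$ has value $1$ on the path. In that case some $x_i$ lies in $B_p$, or $\nu_p(x_0)\ne\nu_p(x_n)$. Taking expected cardinalities gives
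$$d(fx,fx')\le d_w(x,x')+K_f\qquad(x'\in L(x)).\tag{4.2}$$
Here $d_w$ is the path metric on the leaf in which an edge $\{x,x'\}$ has length $\boldsymbol\delta(1+w(x)+w(x'))$. The constant $K_f$ is finite but uncontrolled.

**Removing the additive constant.** For $y\in L(fx)$ put
$$r_x(y)=\sup_{x'\in L(x)}\big(d(y,fx')-d_w(x,x')\big).$$
This is finite by (4.2) and at least $d(y,fx)$, so it attains a minimum. Let $\bar f(x)=f(x)u$ be the minimizer for which $u$ comes first in a fixed enumeration of $G$. The construction commutes with translations on both sides, which gives the equivariance statements.

Let $x,x'$ be adjacent, and put $y=\bar fx$ and $y'=\bar fx'$. Since $|r_x-r_{x'}|\le d_w(x,x')$, we have $r_x(y')\le r_x(y)+2d_w(x,x')$.

Let $y''$ be a vertex nearest the middle of $[y,y']$. By hyperbolicity, every $z$ in that leaf satisfies
$$d(y'',z)\le\max\{d(y,z),d(y',z)\}-\tfrac12d(y,y')+\boldsymbol\delta.$$
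Therefore
$$r_x(y)\le r_x(y'')\le r_x(y)+2d_w(x,x')-\tfrac12d(y,y')+\boldsymbol\delta.$$
So $d(\bar fx,\bar fx')\le4d_w(x,x')+\boldsymbol\delta$, and (4.1) finishes the proof. ∎

### 4.2. Uniqueness

**Lemma 4.2.** *If $f\sim f'$, then $\operatorname{Avg}_x d(fx,f'x)\le\boldsymbol\delta\,(1+\operatorname{AD}(f)+\operatorname{AD}(f'))$.*

*Proof.* For $p\in G$ the set $U_p=\{x:p\in C(fx,f'x)\}$ is finite. Leaves are non-amenable, so $|U_p|$ is at most $\boldsymbol\delta$ times the number of edges leaving $U_p$.

An edge $\{x,x'\}$ leaves $U_p$ exactly when $p\in C(fx,f'x)+C(fx',f'x')$. This set is the sum of $C(fx,fx')$, $C(f'x,f'x')$ and two sets of the form $\Delta$. Sum over $p\in\phi(H)\backslash G$ using (1.1), and take expectations. ∎

### Summary of Section 4

Lemma 1.4 and Proposition 4.1 prove Theorem B. By Lemma 4.2, the resulting map is unique up to bounded average distance.

## 5. Multiplicity

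For an admissible $f$ put
$$m_f^D(x)=\#\{x'\in L(x):d(fx,fx')\le D\},\qquad m_f=m_f^0.$$
Exchanging the order of summation gives
$$\operatorname{Avg}\big(m_f^D/m_f\big)\le\beta(D).\tag{5.1}$$

**Proposition 5.1.** *For all $C,D\ge0$ and $\eta>0$ there is $M$ such that, for every admissible $f$ with $\operatorname{AD}(f)\le C$, the set $\{m_f^D>M\}$ has density at most $\eta$.*

Collapsing many large fibres would leave too few cells to carry the topology of the leaves. This adapts the lower bound on complexity in [Laz].

*Proof.* By (5.1) it suffices to treat $m=m_f$. Fix a type $t$ and consider only points of that type.

**An almost invariant set.** Let $0<\epsilon<1$, and put $D_0=C/\epsilon$ and $\kappa=\beta(D_0)/\epsilon$. Call $x$ *wild* if $|\nabla f|(x)>D_0$ or $m_f^{D_0}(x)>\kappa m(x)$. Wild points have density at most $2\epsilon$. If $x$ is not wild, then its neighbours $x'$ satisfy $m(x')\le\kappa m(x)$.

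Let $M_0$ be large in terms of $C$ and $\epsilon$. For some integer $0\le i\le1/\epsilon$, the set $\{M_0\kappa^i<m\le M_0\kappa^{i+1}\}$ has density at most $\epsilon$. Put
$$U=\{m>M_0\kappa^{i+1}\}.$$
The set $\partial U$ of points outside $U$ with a neighbour in $U$ then has density at most $3\epsilon$. It is enough to show that $U$ has density at most $\boldsymbol\delta\epsilon$.

**Collapsing.** If $V_t$ is virtually free, let $W$ be a free subgroup of finite index. Otherwise let $W=V_t$. Partition $U$ into the intersections of the fibres of $f$ with the cosets $xW$. As $\phi$ is injective, $H$ permutes these pieces freely.

So there is an $H$-equivariant map $c$ that is the identity off $U$ and sends each piece to one of its points. It moves points a bounded distance, and $c(U)$ has density at most $\boldsymbol\delta/M_0$.

Fix $j$ and $R$, which will depend only on $V_t$. Let $\Sigma$ be the set of tuples $c(\sigma)$, where $\sigma=(x_0,\dots,x_j)$ lies in a leaf, has diameter at most $R$, and meets $U$.

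The tuples $\sigma$ for which $\mathcal B_R(x_0)$ contains a wild point or meets $\partial U$ have density at most $\boldsymbol\delta\epsilon$. The others lie in $U$ and satisfy $f(\sigma)\subset\mathcal B_{RD_0}(fx_0)$. For these, $c(x_0)$ determines $c(\sigma)$ up to $\boldsymbol\delta\beta(RD_0)^j$ possibilities. So, for large $M_0$,
$$\Sigma\text{ has density at most }\boldsymbol\delta\epsilon.\tag{5.2}$$

**Case 1: $V_t$ is not virtually free.** By Bestvina and Mess [BM], the Rips complex of $V_t$ has nonzero compactly supported integral cohomology in degree $j=\dim\partial V_t+1\ge2$. Let $\alpha$ represent a nonzero class, let $R$ be the Rips parameter, and let $Q$ be as in Corollary 2.3. Transport these to the leaves, and write $\alpha_x$ for the translate of $\alpha$ at $x$.

On ordered simplices, $Q\circ c$ is a chain map that preserves the augmentation and moves supports a bounded distance. The Rips complex is uniformly contractible, so $Q\circ c$ is chain homotopic to the standard map through a homotopy that also moves supports a bounded distance. Hence $\alpha_x\circ Q\circ c$ represents a nonzero class. In particular, $\alpha_x(Q(c\sigma))\ne0$ for some $\sigma$.

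If $x$ is farther than $\boldsymbol\delta$ from the complement of $U$, then $\sigma$ must meet $U$, by Corollary 2.3(1). For such $x$,
$$1\le\sum_{\tau\in\Sigma}\mathbb P\big(\alpha_x(Q\tau)\ne0\big).$$
For fixed $\tau$, the sum of these probabilities over all $x$ is at most $\boldsymbol\delta\,\mathbb E|Q\tau|\le\boldsymbol\delta$. By (5.2), such $x$ have density at most $\boldsymbol\delta\epsilon$. The other points of $U$ are within $\boldsymbol\delta$ of $\partial U$.

**Case 2: $V_t$ is virtually free.** Let $s_1,\dots,s_n$ be a basis of $W$, so that $n\ge2$. Take $j=1$ and $R=\max|s_i|$.

The edges $(x,xs_i)$ form a forest. Their distinct images under $c$, as ordered pairs, form a second graph. The group $H$ acts freely on both graphs, and corresponding components have the same stabilizer. Modulo $H$, this stabilizer is the fundamental group of a component of the first graph, and a quotient of the fundamental group of a component of the second.

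So the density of edges minus the density of vertices cannot decrease under $c$. If $U$ has density $u$, then $c$ removes vertices of density at most $u$. By (5.2), it removes edges of density at least $nu-\boldsymbol\delta\epsilon$. Thus $(n-1)u\le\boldsymbol\delta\epsilon$. ∎

##  6. Recurrence

Fix an injective $\phi:H\to G$ with $[G:H]<\infty$ and a $\phi$-equivariant admissible map $F$. From now on $\boldsymbol\delta$ may depend on $F$.

### 6.1. Random iterates

Let $g_1,g_2,\dots$ be independent and uniform in a set of representatives of $H\backslash G$. Put $f_i=F\circ g_i$. Define $\Phi_{i,i+1}=f_{i+1}$ and
$$\Phi_{ij}=f_j\circ\overline{f_{j-1}\circ\cdots\circ f_{i+1}}\qquad(j>i+1).$$
Write $\Phi_n=\Phi_{0n}$. Then $\Phi_{ij}\sim f_j\cdots f_{i+1}$. Since $F$ is Lipschitz on leaves, $\operatorname{AD}(\Phi_{ij})\le\boldsymbol\delta$.

Call a quantity $a(x,x')=a(f_{i+1},\dots,f_N;x,x')\ge0$ *natural* if it is unchanged when each $f_l$ is replaced by $h_lf_lh_{l-1}^{-1}$ and $x,x'$ by $h_ix,h_ix'$, for arbitrary $h_l\in G$. By Proposition 4.1, this change replaces $\Phi_{jl}$ by $h_l\Phi_{jl}h_j^{-1}$.

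**Lemma 6.1.** *If $a$ is natural, then $\mathbb E\,a(gx,gx')=\mathbb E\,a(x,x')$ for all $g\in G$. In particular the mass transport identity holds:*
$$\mathbb E\sum_{x'\in L(x)}a(x,x')=\mathbb E\sum_{x'\in L(x)}a(x',x).\tag{6.1}$$

*Proof.* Write $g_{i+1}g=hg'_{i+1}$ with $h\in H$ and $g'_{i+1}$ a representative. Then $f_{i+1}g=\phi(h)Fg'_{i+1}$. Repeat with $g_{i+2}\phi(h)$, and so on. The resulting map $(g_l)\mapsto(g'_l)$ is a bijection, which proves the first claim.

It follows that $\mathbb E\,a(x,xu)=\mathbb E\,a(xu^{-1},x)$. Summing over $u$ gives (6.1). ∎

In particular, a natural function of one point satisfies $\mathbb E\,a(x)\le k\,\mathbb E\operatorname{Avg}a$. So the following hold uniformly in $i<j<l$, in $x$, and in $x'\in L(x)$.

- **(R1)** $\mathbb E\,d(\Phi_{ij}x,\Phi_{ij}x')\le\boldsymbol\delta\,d(x,x')$.
- **(R2)** $\mathbb E\,d(\Phi_{jl}\Phi_{ij}x,\Phi_{il}x)\le\boldsymbol\delta$.
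- **(R3)** For all $D,\eta$ there is $M$ with $\mathbb P(m^D_{\Phi_{ij}}(x)>M)\le\eta$.

Here (R1) and (R3) come from Propositions 4.1 and 5.1. For (R2), independence and (R1) give $\mathbb E\operatorname{AD}(\Phi_{jl}\Phi_{ij})\le\boldsymbol\delta$, and Lemma 4.2 applies. By conditioning, the estimates also apply to random points that are independent of $g_{i+1},g_{i+2},\dots$.

By Lemma 6.1, the types of the points $f_n\cdots f_1x$ form a finite Markov chain. A leaf or rigid vertex is *recurrent* if its type is. Let $\pi$ be a stationary distribution whose support is the set of all recurrent types. Let $o=(1,t)$, where $t$ has law $\pi$ and is independent of the $g_i$.

Let $\mu_n$ be the law of the pointed map
$$\Psi:V_t\to V_{t'},\qquad \Phi_n(ou)=\Phi_n(o)\Psi(u),$$
together with the types $t,t'$. These are randomorphisms in the sense of Monod [Mon]. By (R1), the $\mu_n$ are tight for the topology of pointwise convergence. Ramsey's theorem and a diagonal argument give integers $n_1<n_2<\cdots$, with $n_{a+1}-n_a\to\infty$, such that
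$$\mu_{n_a}\to\mu'\qquad\text{and}\qquad\mu_{n_b-n_a}\to\mu\qquad(b>a\to\infty).$$

Under both limits, $|\nabla\Psi|(1)$ is integrable by (R1), and preimages of balls are almost surely finite by (R3). Both laws are invariant under change of base point, so they satisfy mass transport.

### 6.2. Reversing time

The next lemma is a quantitative form of Grothendieck's double limit property [Gro] in Hilbert space.

**Lemma 6.2.** *For all $s,\eta>0$ there is $K$ with the following property. Let $y_1,\dots,y_K$ be random points of a countable set, and let $A_1,\dots,A_K$ be random subsets with at most $s$ elements. Then for some $j<i$,*
$$\mathbb P(y_i\in A_j)\ge\mathbb P(y_j\in A_i)-\eta.$$

*Proof.* The number $p_{ij}=\mathbb P(y_i\in A_j)$ is the $L^2$ inner product of the indicators of $y_i$ and $A_j$. These have norms at most $1$ and $\sqrt s$. By Hilbert's inequality, the matrix with off-diagonal entries $1/(j-i)$ and zero diagonal has norm less than $4$. Hence
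$$\sum_{i<j}\frac{p_{ij}-p_{ji}}{j-i}\le4K\sqrt s.$$
If the conclusion failed, the left side would be at least $\eta K(\log K-1)$. ∎

For a family $u=(u_t)$ with $u_t\in V_t$, write $xu=xu_t$, where $t$ is the type of $x$.

**Proposition 6.3.** *For every $\eta>0$ there is $D$ with the following property. Suppose $u$ and $\rho$ satisfy*
$$\mathbb P\big(d(\Phi_n(o),\Phi_n(ou))>\rho\big)\le\eta\quad\text{for all large }n.\tag{6.2}$$
*Then there are arbitrarily large $a<b$ such that, for $n=n_b-n_a$, with probability at least $1-10\eta$ there exist*
$$z\in\mathcal B_D(\Phi_no),\quad w\in\mathcal B_{\rho+D}(o)\qquad\text{with}\qquad d(\Phi_nw,zu)\le D.\tag{6.3}$$

The point is that $D$ does not depend on $u$ or $\rho$.

*Proof.* **Constants.** Choose $D_1$ so that the distance in (R2) exceeds $D_1$ with probability at most $\eta$. Choose $M$ from (R3) for $D=0$ and $\eta$, and put $M'=M^2\beta(D_1)^2$. Choose $D_2$ so that the distance in (R2) exceeds $D_2$ with probability at most $\eta/M'$. Finally choose $D\ge D_1$ with
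$$\mu'\big(\exists v:\ |v|>D,\ |\Psi v|\le D_1+D_2\big)<\eta.\tag{6.4}$$

Now let $u,\rho$ be given. Take $K$ from Lemma 6.2 for $s=\beta(\rho+D_1)\beta(D_1)$. For large $a_0$ put
$$N=n_{a_0+K}+1,\qquad I=\{N-n_a:a_0<a\le a_0+K\}.$$
For $i\in I$ let $x_i=\Phi_io$ and $y_i=\Phi_{iN}(x_iu)$. Let $A_i$ be the $D_1$-neighbourhood of $\Phi_{iN}(\mathcal B_{\rho+D_1}(x_i))$. The point $x_i$ is independent of $g_{i+1},g_{i+2},\dots$, and its type has law $\pi$.

**Forwards.** Let $i<j$ lie in $I$, and put $w=\Phi_{ij}(x_iu)$. By (6.2) and (R2), with probability at least $1-3\eta$,
$$d(w,\Phi_{ij}x_i)\le\rho,\qquad d(\Phi_{ij}x_i,x_j)\le D_1,\qquad d(\Phi_{jN}w,y_i)\le D_1.$$
Thus $\mathbb P(y_i\in A_j)\ge1-3\eta$.

**Backwards.** Lemma 6.2 now gives $j<i$ in $I$ with $\mathbb P(y_i\in A_j)\ge1-4\eta$. Write
$$\Phi=\Phi_{ji},\qquad\Phi'=\Phi_{iN},\qquad\Phi''=\Phi_{jN},\qquad x=x_j,\qquad z=x_i.$$
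With probability at least $1-7\eta$, there is $w\in\mathcal B_{\rho+D_1}(x)$ such that
$$d(\Phi x,z)\le D_1,\quad m_\Phi(x)\le M,\quad m_{\Phi'}(zu)\le M,\quad d(\Phi'(zu),\Phi''w)\le D_1.\tag{6.5}$$

The point $w$ depends on the maps, so (R2) cannot be applied to it directly. For arbitrary points $x,w$ of one leaf, say that *$x$ selects $w$* if (6.5) holds for some $z$. This relation is natural.

A given $w$ is selected by at most $M'$ points. Indeed, there are at most $\beta(D_1)$ choices for $\Phi'(zu)$, then $M$ for $z$, then $\beta(D_1)$ for $\Phi x$, and then $M$ for $x$.

By (6.1), the probability that $x_j$ selects some $w$ with $d(\Phi'\Phi w,\Phi''w)>D_2$ is at most $M'\cdot\eta/M'$. So with probability at least $1-8\eta$ we also have
$$d(\Phi'(\Phi w),\Phi'(zu))\le D_1+D_2.\tag{6.6}$$

**Cancelling $\Phi'$.** Apply (R1) to all points of $\mathcal B_{\rho+D_1}(x)$. After discarding probability $\eta$, we get $d(\Phi w,zu)\le\rho'$, where $\rho'$ depends on $\eta,u,\rho$ but not on $a_0$.

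The map $\Phi'$, pointed at $zu$, has law $\mu_{n_a}$ for some $a>a_0$. Consider the event that some point at distance in $(D,\rho']$ from the base point has image within $D_1+D_2$ of the image of the base point. It involves finitely many coordinates. By (6.4), it has probability at most $\eta$ when $a_0$ is large.

So (6.6) gives $d(\Phi w,zu)\le D$ with probability at least $1-10\eta$. The map $\Phi$ pointed at $x$ has law $\mu_{i-j}$, and $i-j=n_b-n_a$ with $b>a>a_0$. ∎

### 6.3. Recurrent leaves are filled

**Proposition 6.4.** *If $v$ is a recurrent vertex, then $\phi(H_v)$ has finite index in $G_{Fv}$.*

*Proof.* Suppose not. Let $x_*$ be a point in the leaf of $v$, of type $t$, and let $t'$ be the type of $Fx_*$. Write $F(L(x_*))=F(x_*)Z$. Then $Z\subset V_{t'}$ is a finite union of cosets of a subgroup of infinite index.

The last map in $\Phi_n$ is $F\circ g_n$. With probability $c=\pi(t)/[G:H]$, the point to which this $F$ is applied in computing $\Phi_no$ lies in $Hx_*$. In that case
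$$\Phi_n(L(o))\subset\Phi_n(o)Z.\tag{6.7}$$

Take $D$ from Proposition 6.3 for $\eta=c/11$. By B. H. Neumann's lemma, a group is not a finite union of cosets of infinite index subgroups. So we may choose
$$u_{t'}\in V_{t'}\setminus\mathcal B_D(1)\,Z\,\mathcal B_D(1).$$
Let the other entries of $u$ be trivial. By (R1), (6.2) holds for some $\rho$.

For some $n$, the events (6.3) and (6.7) then occur together with positive probability. This gives $u_{t'}\in\mathcal B_D(1)Z\mathcal B_D(1)$, a contradiction. ∎

### 6.4. Axes do not shrink

For $\gamma\in V_t$ and $x=(1,t)$ put
$$\ell_n(\gamma)=\mathbb E\lim_{r\to\infty}\frac1r\,d\big(f_n\cdots f_1(x),\,f_n\cdots f_1(x\gamma^r)\big).$$
The limit exists because each composition is equivariant for some power of $\gamma$.

**Proposition 6.5.** *If $t$ is recurrent and $\gamma\in V_t$ has infinite order, then $\inf_n\ell_n(\gamma)>0$.*

*Proof.* Suppose not. The maps $\Phi_l$ and $f_l\cdots f_1$ are at bounded distance, so either may be used to compute $\ell_l(\gamma)$. For $n>l$, (R1) and (R2) give
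$$\mathbb E\,d(\Phi_nx,\Phi_n(x\gamma^r))\le\boldsymbol\delta+\boldsymbol\delta\,\mathbb E\,d(\Phi_lx,\Phi_l(x\gamma^r)).$$
Hence for every $\epsilon>0$ the left side is at most $\epsilon r$ for all large $r$ and $n$.

Put $c=\pi(t)/2$ and $\eta=c/10$, and take $D$ from Proposition 6.3. Apply that proposition with $u_t=\gamma^r$, the other entries trivial, and $\rho=\epsilon r/\eta$.

The event (6.3) involves finitely many coordinates, so we may pass to $\mu$. For every $\epsilon$ and all large $r$, with $\mu$-probability at least $c$, the target of $\Psi$ is $V_t$ and there are $z,w$ with
$$|z|\le D,\qquad|w|\le\epsilon r/\eta+D,\qquad d(\Psi w,z\gamma^r)\le D.\tag{6.8}$$

The set $z\langle\gamma\rangle$ is a quasigeodesic. So there is $\kappa=\kappa(\gamma)$ such that, if $y,y'$ have nearest points $z\gamma^s,z\gamma^{s'}$ on it, then:

- $|s-s'|\le\kappa d(y,y')+\kappa$;
- if $|s-s'|\ge\kappa$, then $[y,y']$ passes within $\kappa$ of $z\gamma^i$ for every $i$ between $s$ and $s'$.

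Call a point *$R$-covered* if it lies within $\kappa$ of a geodesic $[\Psi v,\Psi v']$ of length at least $R$, with $v,v'$ adjacent. Assume (6.8), and project the image of a geodesic from $1$ to $w$ onto $z\langle\gamma\rangle$. Every step that jumps more than $\kappa R+\kappa$ covers the points that it passes. So $z\gamma^s$ is $R$-covered for all but
$$(\kappa R+\kappa+1)(\epsilon r/\eta+D)+\boldsymbol\delta(\gamma,D)\tag{6.9}$$
of the integers $s\in[1,r]$.

Choose $M$ with $\mu(m_\Psi(1)>M)\le c/2$. For fixed $s$, let $E_s$ be the event that the target is $V_t$, that $m_\Psi(1)\le M$, and that $z\gamma^s$ is $R$-covered for some $|z|\le D$.

An edge whose image has length $l\ge R$ covers at most $\boldsymbol\delta(\gamma)l$ points. Right multiplication by $\gamma^s$ is injective, so this edge witnesses $E_s$ for at most $\boldsymbol\delta(\gamma)l\beta(D)M$ choices of base point. Mass transport gives
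$$\mu(E_s)\le\boldsymbol\delta(\gamma)\beta(D)M\int_{|\nabla\Psi|(1)\ge R}|\nabla\Psi|(1)\,d\mu.$$
By integrability, we may fix $R$ so that $\mu(E_s)<c/4$ for all $s$.

Now choose $\epsilon$ small and $r$ large, so that (6.9) is at most $r/2$. Then $\sum_{s=1}^r\mu(E_s)\ge(c/2)(r/2)$, a contradiction. ∎

### Summary of Section 6

On recurrent vertex groups, $\phi$ is an isomorphism between finite index subgroups. The expected translation length of each infinite order element of such a group stays bounded below under random iteration.

If $T$ is a point, then Proposition 6.4 already shows that $\phi(H)$ has finite index.

## 7. Proof of Theorem A

We keep the notation of Section 6. The *index ratio* of an isomorphism $A'\to B'$ between finite index subgroups of groups $A$ and $B$ is $[B:B']/[A:A']$. It is unchanged by restriction and multiplicative under composition.

By [Laz, Theorem A], isomorphic finite index subgroups of a non-elementary hyperbolic group have equal indices. So for such groups $A,B$ the index ratio depends only on $A$ and $B$.

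**Step 1: extending $F$ to edges.** The map $F$ sends recurrent vertices to recurrent vertices. If $v$ is recurrent and $v'\ne v$ is rigid, then
$$Fv'\ne Fv.\tag{7.1}$$
Otherwise, by Proposition 6.4, the elementary group $H_v\cap H_{v'}$ would have finite index in $H_{v'}$.

Let $w$ be a two-ended vertex adjacent to a recurrent $v$, and let $v'$ be any other neighbour of $w$. A finite index subgroup of $\phi(H_w)$ fixes the nondegenerate segment $[Fv,Fv']$. By (J1), this segment has length two, and its midpoint depends only on $w$. Call the midpoint $Fw$.

Thus $F$ extends equivariantly to the set $\mathcal E$ of edges with a recurrent endpoint. It is injective on $\mathcal E$, by (7.1), (J1) and the injectivity of $\phi$.

**Step 2: counting edges.** For a recurrent $v$ and an edge $e$ at $v$, put
$$\iota(v)=\frac{[G_{Fv}:\phi(H_v)]}{[G_v:H_v]},\qquad s(e)=\frac{[G_{Fe}:\phi(H_e)]}{[G_e:H_e]}.$$
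For $G$-orbits $\tau,\tau'\subset\mathcal E$, choose $e\in\tau$ with rigid endpoint $v$, and define
$$A(\tau,\tau')=\mathbb E\Big[\frac{s(g_1e)}{\iota(g_1v)}\,\mathbf 1_{\{F(g_1e)\in\tau'\}}\Big].$$
Write $\pi(\tau)=\pi(v)$ for the $\pi$-measure of the type of $v$.

The edge $g_1e$ lies in the $H$-orbit of a given $e'\in\tau$ with probability $[G_{e'}:H_{e'}]/[G:H]$. Hence
$$\sum_\tau\pi(\tau)A(\tau,\tau')=\sum_v\frac{\pi(v)}{\iota(v)[G:H]}\sum_e[G_{Fe}:\phi(H_e)].$$
Here $v$ runs over the $H$-orbits of recurrent vertices, and $e$ over the $H_v$-orbits of edges at $v$ with $Fe\in\tau'$.

The inner sum vanishes unless $Fv$ has the type of the rigid endpoints of $\tau'$. If it has that type, then $G_{Fv}$ is transitive on the edges of $\tau'$ at $Fv$. Since $F$ is injective on $\mathcal E$, the inner sum is then at most $[G_{Fv}:\phi(H_v)]$. Equality holds exactly when all these edges are images of edges at $v$.

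By the definition of $\iota$ and the stationarity of $\pi$, it follows that
$$\sum_\tau\pi(\tau)A(\tau,\tau')\le\pi(\tau').\tag{7.2}$$
If equality holds for all $\tau'$, then for every recurrent $v$ the edges at $v$ map onto the edges at $Fv$.

**Step 3: equality in (7.2).** By independence,
$$\sum_{\tau'}A^n(\tau,\tau')=\mathbb E[s_n/\iota_n],$$
where $s_n$ and $\iota_n$ are the index ratios induced by $f_n\cdots f_1$ on $G_e$ and $G_v$. The ratio $\iota_n$ depends only on the initial and final types, so $\iota_n\le\boldsymbol\delta$.

Choose $e\in\tau$ with $G_e\le V_t$, and let $\gamma\in G_e$ have infinite order. In a two-ended group, the translation length of an infinite order element is proportional to the index of the subgroup it generates. There are finitely many orbits of edges, so $\ell_n(\gamma)\le\boldsymbol\delta(\gamma)\,\mathbb E s_n$. By Proposition 6.5, no row of $A^n$ tends to zero.

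By (7.2), the matrix
$$B(\tau',\tau)=\pi(\tau)A(\tau,\tau')/\pi(\tau')$$
is substochastic, and no column of $B^n$ tends to zero. So the finite chain defined by $B$ has no transient state. Therefore $B$ is stochastic, and every transition of $A$ lies on a cycle of transitions. In particular, equality holds in (7.2).

**Step 4: two-ended vertices.** Let $r(w)$ be the number of recurrent neighbours of a two-ended vertex $w$, and suppose $r(w)\ge1$. By (7.1), $r(Fw)\ge r(w)$. Since $r$ is $G$-invariant and every transition lies on a cycle, equality holds.

So $F$ maps the recurrent neighbours of $w$ onto those of $Fw$. By (7.1) again, it maps non-recurrent neighbours to non-recurrent neighbours.

Consider the non-recurrent types that occur at distance two from a recurrent vertex. We have just shown that they form a closed set for the Markov chain on types. A nonempty closed set contains a recurrent type, so this set is empty. As $T$ is connected, every rigid vertex is recurrent.

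**Step 5: conclusion.** The map $F:T\to T$ is now defined everywhere. It is locally surjective by Steps 3 and 4, and hence surjective. So $\phi(H)$ has finitely many orbits of leaves. By Proposition 6.4, the stabilizer in $\phi(H)$ of each leaf has finitely many orbits on that leaf.

Thus $\phi(H)\backslash X$ is finite, and $\phi(H)$ has finite index in $G$. This index equals $[G:H]$ by [Laz]. ∎

## 8. Applications

### 8.1. Examples

*Proof of Corollary 1.2.* An infinite hyperbolic group with property (T) is one-ended, is not virtually a surface group, and fixes a point in every tree on which it acts. So its JSJ decomposition is a single rigid vertex.

The same conclusion holds when the boundary is a Menger curve or a Sierpiński carpet, since these spaces have no local cut points. With overwhelming probability, random groups at density less than $1/2$ are hyperbolic with Menger curve boundary [DGP].

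A hyperbolic group $F_n\rtimes\mathbb Z$ is one-ended and has Euler characteristic zero. So the Euler characteristics of its JSJ vertex groups sum to zero. Each is at most zero, by the description of finitely generated subgroups in [FH]. A hanging Fuchsian vertex group would have negative Euler characteristic, so there is none.

Theorem A applies in every case. ∎

### 8.2. Mutual embeddings

*Proof of Corollary 1.3.* Let $\alpha:H\to G'$ and $\alpha':H'\to G$ be embeddings of finite index subgroups of $G$ and $G'$. The composition $\alpha'\alpha$ is defined on a finite index subgroup of $G$. By Theorem A, its image has finite index. Hence $\alpha'(H')\cong H'$ has finite index in $G$. ∎
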